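\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\numberwithin{equation}{section}

\begin{document}

\title[Twisted sheaves and the fundamental group]
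{The dimension of moduli spaces of twisted sheaves and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(X,H)$ be a smooth polarized complex surface and $\alpha$ a class in $\Br(X)$.
Moduli spaces of stable $\alpha$-twisted sheaves on $X$ were constructed by
Yoshioka \cite{Y} and Lieblich \cite{Li}.
The tangent space at $E$ is $\Ext^1(E,E)$.
One would like to estimate it by the rank $r$ and the discriminant $\Delta(E)$,
which is $c_2(\cE nd(E))$ for a locally free $E$.
On a $K3$ surface its dimension is $\Delta(E)-2r^2+2$ for every $\alpha$ \cite{Y}.
On an arbitrary surface, the Le Potier--Simpson estimate gives
\begin{equation}\label{eq:classical}
\dim \Ext^1(E,E) \leq \Delta(E)+cr^2,
\end{equation}
where $c$ comes from the intersection numbers of $H$ and $K_X$.
Much more is known when $\Delta(E)$ is large (cf. \cite{HL}, \cite{Li}).
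These results say little when $\Delta(E)/r^2$ is small, that is,
near the boundary given by Bogomolov's inequality.
Questions in which the rank is allowed to grow in this way were
emphasized by Douglas, Reinbacher and Yau \cite{DRY}.
On the boundary itself, a $\mu$-stable $E$ comes from a projective unitary
representation of $\pi_1(X)$, and its deformations are governed by this group.

In this paper, we show that the fundamental group continues to bound the
deformations away from the boundary, with an error linear in the discriminant.
Let $d$ be the least number of elements which generate $\pi_1(X)$
together with a subgroup having Kazhdan's property (T).
We prove that
\begin{equation}\label{eq:intro}
\dim \Ext^1(E,E) \leq \frac{d}{2}\,r^2+C\Delta(E)
\end{equation}
for all $\mu$-semi-stable twisted sheaves, where $C$ depends
neither on the rank nor on the Brauer class (Theorem \ref{thm:main}).
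The coefficient $d/2$ is best possible whenever $d=b_1(X)$.
If $\pi_1(X)$ has property (T), the first term disappears.
Then every moduli space of stable twisted sheaves, on $X$ and on all its finite
\'etale covers, has dimension at most $C\Delta$ with a single constant $C$.
This applies to the surface sections of compact quotients of irreducible
bounded symmetric domains of rank at least 2, and it extends the
rigidity of their unitary local systems to sheaves which are not flat.
For compact irreducible quotients of the bidisc, where property (T) fails,
we show that $d$ can be replaced by any positive number.

The idea of the proof is to treat a connection as an approximate representation
of $\pi_1(X)$. Its relations are nearly satisfied on a subspace whose
codimension is bounded by the energy of the connection, not by the rank.
If there were too many harmonic forms, a limit would produce a harmonic form
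with coefficients in a true unitary representation, which the group excludes.

In section \ref{sect:eigen}, we carry this out for an arbitrary
unitary connection on a closed Riemannian manifold (Theorem \ref{thm:eigen}).
In section \ref{sect:moduli}, we deduce \eqref{eq:intro},
and also a bound for the Morse index of Yang--Mills connections.
All our results are upper bounds. We prove no existence theorem for
stable sheaves, and the constant $C$ is not effective.

Theorem \ref{thm:eigen} is an inequality of Cwikel--Lieb--Rozenblum type in which
the positivity comes from the fundamental group instead of the Ricci curvature.
The classical inequality was applied to Yang--Mills connections by
Gursky, Kelleher and Streets \cite{GKS}.
The relation between almost flat bundles and almost representations goes back to
Connes, Gromov and Moscovici \cite{CGM}.
For perturbations which are small in the operator norm, the persistence of
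spectral gaps and of cohomology vanishing was studied by
Manuilov and You \cite{MY} and by Bader and Nowak \cite{BN}.
Harmonic forms with Hilbert space coefficients were obtained as limits,
in connection with property (T), by Mok \cite{Mo} and by
Korevaar and Schoen \cite{KS}.

\section{Twisted sheaves}\label{sect:twisted}

Notation: We write $\ext^i$ for $\dim \Ext^i$.
For a linear map $T$ between finite dimensional Hermitian spaces,
$|T|:=(T^*T)^{1/2}$, and $\|T\|_p:=(\tr |T|^p)^{1/p}$ is the Schatten norm.
The trace is not normalized.

\subsection{The discriminant of a pair}

Let $(X,H)$ be as in the introduction and $\omega$ a K\"ahler form in $c_1(H)$.
By the Kummer sequence, $\alpha \in \Br(X)$ is represented on an analytic open
covering by a cocycle of roots of unity.
An $\alpha$-twisted sheaf is then a family of coherent sheaves on the open sets,
with gluing maps whose failure to be a cocycle is $\alpha$.
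For two such sheaves $E$ and $F$, the complex ${\bf R}\cH om(E,F)$ is untwisted.
If $E$ and $F$ have positive rank, the difference of their slopes is
\[
\mu(F)-\mu(E)=\frac{(c_1({\bf R}\cH om(E,F)),H)}{\rk E \cdot \rk F}.
\]
This defines $\mu$-stability and $\mu$-semi-stability of torsion free twisted sheaves.
Sheaves of positive rank which are semi-stable in the sense of \cite{Y}
are $\mu$-semi-stable.

\begin{defn}
We set $\Delta(E,F):=-\ch_2({\bf R}\cH om(E,F))$ and $\Delta(E):=\Delta(E,E)$.
\end{defn}

The number $\Delta(E,F)$ is symmetric, and additive in each variable.

\begin{lem}\label{lem:hull}
Let $E,F$ be torsion free, and let $E',F'$ be their double duals. Then
$\lambda:=\Delta(E,F)-\Delta(E',F') \geq 0$ and
$\ext^1(E,F) \leq \ext^1(E',F')+\lambda$.
\end{lem}

\begin{proof}
Let $l_E$ and $l_F$ be the lengths of $E'/E$ and $F'/F$.
The Chern characters of $\cH om(E',F')$ and ${\bf R}\cH om(E,F)$ differ by
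$l_F\rk E+l_E\rk F$ times the class of a point.
So this number is $\lambda$, and $\chi(E,F)=\chi(E',F')-\lambda$.
We have $\hom(E,F) \leq \hom(E',F')$.
By Serre duality \cite{C},
\[
\ext^2(E,F)=\hom(F,E\otimes K_X) \leq \hom(F',E'\otimes K_X)=\ext^2(E',F').
\]
The claim follows from $\ext^1=\hom+\ext^2-\chi$.
\end{proof}

\subsection{Hermite--Einstein metrics}

We use the twisted version of Donaldson's theorem \cite{W}, \cite{P}:
a $\mu$-stable locally free twisted sheaf has Hermitian metrics on the open sets,
preserved by the gluing maps, whose curvature $\Theta$ satisfies
$i\Lambda_\omega\Theta=c \cdot \mathrm{id}$ for a constant $c$.

\begin{lem}\label{lem:energy}
Let $E,F$ be $\mu$-stable locally free $\alpha$-twisted sheaves of the same slope.
Then $V:=\cH om(E,F)$ has a Hermitian metric whose curvature satisfies
$\int_X\|\Theta\|_2^2=8\pi^2\Delta(E,F)$.
\end{lem}

\begin{proof}
The metrics of $E$ and $F$ induce a Hermite--Einstein metric on $V$.
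Since $\deg V=0$, its curvature is anti-self-dual.
By the Chern--Weil formula, $\int_X\|\Theta\|_2^2=-8\pi^2\ch_2(V)$.
\end{proof}

\section{Small eigenvalues on 1-forms}\label{sect:eigen}

\subsection{The estimate}

Let $M$ be a closed connected Riemannian manifold of dimension $m \geq 4$.
We set $p:=m/2$ and $\Gamma:=\pi_1(M)$.
The letter $C$ denotes positive constants which depend only on $M$.

We recall three facts on a group $\Gamma_0$ with property (T) \cite{BHV}.
It has a finite generating set $\Sigma$.
There is a $\kappa>0$ such that, for every unitary representation $h$ of $\Gamma_0$,
\begin{equation}\label{eq:D}
D:=\sum_{s\in\Sigma}(1-h(s))^*(1-h(s))
\end{equation}
satisfies $D\geq\kappa$ on the orthogonal complement of the invariant vectors.
Finally, every affine isometric action of $\Gamma_0$ on a Hilbert space
has a fixed point (Delorme's theorem).

\begin{defn}
$d(\Gamma)$ is the least integer $d$ such that $\Gamma$ is generated by
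a subgroup $\Gamma_0$ with property (T) and $d$ elements $t_1,\dots,t_d$.
We allow $\Gamma_0=1$.
\end{defn}

Let $V$ be a Hermitian vector bundle of rank $N$ on $M$ with a unitary connection.
We regard its curvature $\Theta$ as a map $V\to\Lambda^2T^*M\otimes V$, and set
$\cE(V):=\int_M\|\Theta\|_p^p$.
For a $V$-valued 1-form $u$, we set
\[
q(u):=\|\nabla u\|^2+(\Ric u,u),\qquad \|u\|_{H^1}^2:=\|\nabla u\|^2+\|u\|^2,
\]
where $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$.

\begin{thm}\label{thm:eigen}
There are $\delta,C>0$, depending only on $M$, with the following property.
Let $V$ be as above, let $W$ be a continuous self-adjoint endomorphism of
$T^*M\otimes V$, and set
\[
e:=\cE(V)+\int_M\|W\|_p^p .
\]
If $Z$ is a vector space of smooth $V$-valued 1-forms such that
\begin{equation}\label{eq:Z}
q(u)+(Wu,u)\leq\delta\|u\|^2 \quad\text{for all $u\in Z$},
\end{equation}
then $\dim Z\leq d(\Gamma)N+Ce$.
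\end{thm}

The proof is given in subsection \ref{subsect:proof}, after some preparations.

\subsection{Two counting lemmas}

Let $\{\varphi_j\}$ be an orthonormal basis of eigenforms of $\nabla^*\nabla+1$ on
$T^*M\otimes V$, with eigenvalues $\lambda_j\geq1$.
Let $L_\Lambda$ be the span of the $\varphi_j$ with $\lambda_j\leq\Lambda$, and
$P_\Lambda$ the orthogonal projection onto $L_\Lambda$.
By \cite{HSU}, the operator norm of the heat kernel of $\nabla^*\nabla$ is at most
the scalar heat kernel of $M$, which is at most $Ct^{-p}$ for $t\leq1$.
Taking $t=1/\Lambda$, we get
\begin{equation}\label{eq:kernel}
\sum_{\lambda_j\leq\Lambda}|\langle\varphi_j(x),\xi\rangle|^2\leq C_0\Lambda^p
\end{equation}
for all $x \in M$ and all unit vectors $\xi\in T_x^*M\otimes V_x$,
where $C_0$ depends only on $M$.
This holds for all $\Lambda>0$, since the sum is empty for $\Lambda<1$.

\begin{lem}\label{lem:low}
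Let $T$ be a bounded measurable bundle map from $T^*M\otimes V$ to a Hermitian bundle,
and let $\eta>0$.
Then $\|Tu\|\leq\eta\|u\|$ on a subspace of $L_\Lambda$ of codimension at most
$C_0\Lambda^p\eta^{-p}\int_M\|T\|_p^p$.
\end{lem}

\begin{proof}
We take an orthonormal basis $\{u_j\}$ of $L_\Lambda$ which diagonalizes the form
$\|Tu\|^2$. Since $p\geq2$, Jensen's inequality gives
$\|Tu_j\|^p\leq(|T|^pu_j,u_j)$.
By \eqref{eq:kernel}, $\sum_ju_j(x)u_j(x)^*\leq C_0\Lambda^p$.
Hence $\sum_j\|Tu_j\|^p\leq C_0\Lambda^p\int_M\|T\|_p^p$.
We discard the $u_j$ with $\|Tu_j\|>\eta$.
\end{proof}

The next lemma is a form of the Cwikel--Lieb--Rozenblum inequality for matrix
potentials (cf. \cite{Hu}, \cite{F}).
We give the proof by Rumin's method \cite{R}, to make sure that the constant
does not depend on $V$.

\begin{lem}\label{lem:CLR}
For $\eta>0$, we have $(|W|u,u)\leq\eta\|u\|_{H^1}^2$ on a subspace of
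$H^1(M,T^*M\otimes V)$ of codimension at most $C\eta^{-p}\int_M\|W\|_p^p$.
\end{lem}

\begin{proof}
The form $(|W|u,u)$ is compact on the Sobolev space $H^1$.
Let $u_1,\dots,u_n$ be $H^1$-orthonormal eigenvectors for all its eigenvalues larger
than $\eta$. We have to bound $n$. We set $\rho(x):=\sum_ju_j(x)u_j(x)^*$.

Let $\xi$ be a unit vector at $x$.
Summing \eqref{eq:kernel} over dyadic intervals, we get
$\sum_{\lambda_j\leq\Lambda}\lambda_j^{-1}|\langle\varphi_j(x),\xi\rangle|^2
\leq4C_0\Lambda^{p-1}$.
The left side is the squared norm of the functional
$u\mapsto\langle(P_\Lambda u)(x),\xi\rangle$ on $H^1$.
By Bessel's inequality and the triangle inequality,
\[
\sum_j|\langle((1-P_\Lambda)u_j)(x),\xi\rangle|^2\geq
\left(\langle\rho(x)\xi,\xi\rangle^{1/2}-2C_0^{1/2}\Lambda^{(p-1)/2}\right)_+^2 .
\]
We sum this over an orthonormal basis of eigenvectors $\xi$ of $\rho(x)$, and
integrate over $x$ and $\Lambda$.
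Since $\int_0^\infty\|(1-P_\Lambda)u\|^2d\Lambda=\|u\|_{H^1}^2$, we obtain
$\int_M\tr\rho^{p/(p-1)}\leq Cn$.
By H\"older's inequality,
\[
\eta n\leq\int_M\tr(|W|\rho)\leq\Bigl(\int_M\|W\|_p^p\Bigr)^{1/p}(Cn)^{1-1/p},
\]
which gives the bound.
\end{proof}

\subsection{An approximate representation}\label{subsect:frames}

We fix a finite covering of $M$ by strongly convex balls $B_i$ of the same radius,
so small that the concentric balls $B_i'$ of three times the radius are relatively
compact in normal coordinate charts.
If $B_i$ meets $B_j$, then $B_j\subset B_i'$.
The nerve of the covering is homotopy equivalent to $M$.
We fix a vertex $i_0$ and a maximal tree of the nerve.
Let $\FF$ be the fundamental group of its 1-skeleton.
Each oriented edge gives an element $\gamma_{ij}=\gamma_{ji}^{-1}$ of $\FF$.
It is trivial for the edges of the tree, and the other edges generate $\FF$ freely.
We have $\Gamma=\FF/K$, where $K$ is the normal subgroup generated by the
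$\gamma_{ij}\gamma_{jk}\gamma_{ki}$ with $B_i\cap B_j\cap B_k\neq\emptyset$.

\begin{lem}\label{lem:frames}
There are smooth unitary frames $U_i:B_i'\times\CC^N\to V_{|B_i'}$ and a homomorphism
$h:\FF\to U(N)$ such that $A_i:=U_i^*\nabla U_i$ and $g_{ij}:=U_i^*U_j$ satisfy
\begin{enumerate}
\item $\int_{B_i'}\|A_i\|_p^p\leq C\cE(V)$,
\item $\int_{B_i\cap B_j}\|g_{ij}-h(\gamma_{ij})\|_p^p\leq C\cE(V)$,
\item $\|h(w)-1\|_p^p\leq C_w\cE(V)$ for $w\in K$, where $C_w$ depends only on $M$ and $w$.
\end{enumerate}
\end{lem}

\begin{proof}
For a Euclidean ball $B$, a function $f\geq0$ and $t\in[0,1]$, we have
\begin{equation}\label{eq:segment}
\int_B\int_Bf((1-t)z+tx)\,dx\,dz\leq2^m\operatorname{vol}(B)\int_Bf,
\end{equation}
because one of $t$ and $1-t$ is at least $1/2$.

(1) We use the normal coordinates on $B_i'$.
For $z\in B_i'$, we take a unitary frame which is parallel along the segments
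starting at $z$. In this frame,
\[
A_x(\zeta)=\int_0^1t\,\Theta_{(1-t)z+tx}(x-z,\zeta)\,dt .
\]
Thus $\|A_x\|_p^p\leq C\int_0^1\|\Theta_{(1-t)z+tx}\|_p^p\,dt$.
By \eqref{eq:segment}, (1) holds on average over $z$, and hence for some $z$.

(2) Let $i<j$ be adjacent. On $B_j$ we have $dg_{ij}=g_{ij}A_j-A_ig_{ij}$.
By (1) and \eqref{eq:segment},
$\int_{B_j}\int_{B_j}\|g_{ij}(x)-g_{ij}(z)\|_p^p\leq C\cE(V)$.
For a suitable $z$, the unitary matrices $h_{ij}:=g_{ij}(z)$ and $h_{ji}:=h_{ij}^{-1}$
therefore satisfy the estimate in (2).
Multiplying the $U_i$ by constant unitary matrices, we may assume that $h_{ij}=1$
on the tree. We set $h(\gamma_{ij}):=h_{ij}$.

(3) Since $g_{ij}g_{jk}g_{ki}=1$ on $B_i\cap B_j\cap B_k$, (2) implies (3) for
$w=\gamma_{ij}\gamma_{jk}\gamma_{ki}$.
Every $w\in K$ is a product of conjugates of such elements.
So the general case follows from the unitary invariance of $\|\cdot\|_p$
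and the triangle inequality.
\end{proof}

\subsection{Periods}\label{subsect:periods}

We fix a partition of unity $\{\chi_i\}$ subordinate to $\{B_i\}$.
Let $\cK_i$ be the Sobolev space $H^1$ of complex 1-forms on $B_i$.

\begin{defn}
A \emph{local form} consists of a unitary representation $h$ of $\FF$ on a Hilbert
space $\cH$ and a family $v=(v_i)$ with $v_i\in\cK_i\otimes\cH$. We set
\[
\|v\|^2:=\sum_i\int\chi_i|v_i|^2,\qquad
Q(v):=\sum_i\int\chi_i\left(|\nabla v_i|^2+\langle\Ric v_i,v_i\rangle\right).
\]
It is \emph{global} if $h(K)=1$ and $v_i=h(\gamma_{ij})v_j$ on $B_i\cap B_j$ for all $i,j$.
\end{defn}

A global form is a 1-form with values in the flat Hilbert bundle defined by $h$.
For such a form, Bochner's formula says that
\begin{equation}\label{eq:bochner}
Q(v)=\|dv\|^2+\|d^*v\|^2 .
\end{equation}

We now attach $d=d(\Gamma)$ vectors of $\cH$ to every local form.
Let $I_i:\cK_i\to L^2(B_i)$ be the bounded operator which sends $\beta$ to the
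function $f$ of mean zero minimizing $\|df-\beta\|$.
If $\beta$ is closed, then $dI_i\beta=\beta$.
Let $c_{ij}\in\cH$ be the mean of $I_iv_i-h(\gamma_{ij})I_jv_j$ over $B_i\cap B_j$, and set
$a_{ij}(\xi):=h(\gamma_{ij})\xi+c_{ij}$.
Then $a_{ji}=a_{ij}^{-1}$.
Composing these maps along the edge loops at $i_0$, we get an affine action
\begin{equation}\label{eq:affine}
\gamma\cdot\xi=h(\gamma)\xi+c_v(\gamma)
\end{equation}
of $\FF$ on $\cH$.
For a fixed $\gamma$, the vector $c_v(\gamma)$ is a finite sum of terms
$(\phi\otimes h(w))v_i$, where $\phi\in\cK_i^*$ and $w\in\FF$ do not depend on $(h,v)$.
We lift $\Sigma$ and $t_1,\dots,t_d$ to $\FF$, define $D$ by \eqref{eq:D}, and set
\begin{equation}\label{eq:periods}
\begin{split}
\xi(v)&:=\max(D,\kappa)^{-1}\sum_{s\in\Sigma}(1-h(s))^*c_v(s),\\
\ell_\nu(v)&:=t_\nu\cdot\xi(v)-\xi(v),\qquad \nu=1,\dots,d.
\end{split}
\end{equation}
Here $\max(D,\kappa)^{-1}$ is given by the continuous functional calculus.
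For a fixed $h$, the $\ell_\nu(v)$ are linear in $v$.

\begin{lem}\label{lem:periods}
If $(h,v)$ is global, $Q(v)\leq0$ and $\ell_\nu(v)=0$ for all $\nu$, then $v=0$.
\end{lem}

\begin{proof}
By \eqref{eq:bochner}, $dv=0$ and $d^*v=0$.
The functions $f_i:=I_iv_i$ satisfy $df_i=v_i$.
Since $B_i\cap B_j$ is connected, $f_i=a_{ij}(f_j)$ there.
For a triangle of the nerve, $a_{ij}a_{jk}a_{ki}$ is therefore a translation with a
fixed point. Thus \eqref{eq:affine} is an action of $\Gamma$.

By Delorme's theorem, $\Gamma_0$ fixes a point $\xi_0$, which we may take orthogonal to
the $h(\Gamma_0)$-invariant vectors.
Then $c_v(s)=(1-h(s))\xi_0$ for $s\in\Sigma$, so that
$\xi(v)=\max(D,\kappa)^{-1}D\xi_0=\xi_0$.
Since $\ell_\nu(v)=0$, the $t_\nu$ also fix $\xi_0$. Hence $\Gamma$ fixes $\xi_0$.
Transporting $\xi_0$ along the tree, we get vectors $\xi_i$ with $\xi_i=a_{ij}(\xi_j)$
for all edges. The functions $f_i-\xi_i$ glue to a section $f$ of the flat bundle
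with $df=v$. Therefore $\|v\|^2=(f,d^*v)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eigen}}\label{subsect:proof}

There are three steps.
With the frames of Lemma \ref{lem:frames}, a $V$-valued 1-form $u$ gives a
local form $v_i:=U_i^*u$, and $\|v\|=\|u\|$.
We may assume that $Z$ is finite dimensional.

\medskip
Step 1 (Removal of the error terms):

\begin{lem}\label{lem:good}
There is a constant $C_1$ with the following property.
For $\varepsilon>0$ and a finite set $K_0\subset K$, there is an integer $n\geq 1$,
independent of $V$ and $W$, such that if $Z$ satisfies \eqref{eq:Z} with $\delta=1/n$,
then there is a space $Z'$ of smooth $V$-valued 1-forms with $\dim Z'\geq\dim Z-ne$
whose unit vectors satisfy
\begin{equation}\label{eq:good}
\begin{gathered}
\|v_i\|_{H^1(B_i)}\leq C_1,\qquad Q(v)\leq\varepsilon,\\
\|v_i-h(\gamma_{ij})v_j\|_{L^2(B_i\cap B_j)}\leq\varepsilon,\qquad
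\|(h(w)-1)v_i\|_{L^2(B_i)}\leq\varepsilon\quad(w\in K_0).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Let $0<\eta\leq1/2$ and $n\geq1/\eta$.
We set $b:=1+\sup|\Ric|$, $a:=2(b+1)$ and $\Lambda:=a/\eta^2$.
Let $Z_1$ be the intersection of $Z$ with the subspace in Lemma \ref{lem:CLR}.
For a unit vector $u\in Z_1$,
\[
\|u\|_{H^1}^2-b\leq q(u)\leq\eta+\eta\|u\|_{H^1}^2 .
\]
Hence $\|u\|_{H^1}^2\leq a$, $q(u)\leq(1+a)\eta$ and $\|u-P_\Lambda u\|\leq\eta$.
Since $\|\nabla P_\Lambda u\|\leq\|\nabla u\|$, we also have
$q(P_\Lambda u)\leq q(u)+2b\eta$.
Thus $P_\Lambda$ is injective on $Z_1$, and the unit vectors $u$ of $P_\Lambda Z_1$ satisfy
$\|u\|_{H^1}^2\leq4a$ and $q(u)\leq C\eta$.

We apply Lemma \ref{lem:low} to the finitely many maps
\[
1_{B_i}A_iU_i^*,\qquad
1_{B_i\cap B_j}(g_{ij}-h(\gamma_{ij}))U_j^*,\qquad
1_{B_i}(h(w)-1)U_i^*\quad(w\in K_0),
\]
tensored with the identity of $T^*M$.
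Let $Z'$ be the intersection of $P_\Lambda Z_1$ with the resulting subspaces.
By Lemmas \ref{lem:CLR} and \ref{lem:frames}, $\dim Z'\geq\dim Z-C'e$, where $C'$ depends
only on $M$, $\eta$ and $K_0$.
Let $u\in Z'$ be a unit vector.
Since $\nabla v_i=U_i^*\nabla u-A_iv_i$ and $\|A_iv_i\|_{L^2(B_i)}\leq\eta$,
the $H^1$-norms of the $v_i$ are bounded by a constant $C_1$, and $Q(v)\leq C\eta$.
Since $v_i=g_{ij}v_j$, the last two norms in \eqref{eq:good} are at most $\eta$.
We now choose $\eta$ small in terms of $\varepsilon$, and then $n\geq\max(C',1/\eta)$.
\end{proof}

Step 2 (Passage to the limit):
Let $(h_k,v_k)$, $k=1,2,\dots$, be local forms with values in Hilbert spaces $\cH_k$.
Assume that $\|v_k\|=1$ and that \eqref{eq:good} holds with $\varepsilon=1/k$ and $K_0=K_k$,
where $K_1\subset K_2\subset\cdots$ are finite sets with union $K$.
We fix a non-principal ultrafilter and take all limits along it.
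Let $\cH_\infty$ be the ultraproduct of the $\cH_k$, and $h$ the
representation of $\FF$ on it defined by the $h_k$.

Let $\cK$ be a separable Hilbert space and $f_k\in\cK\otimes\cH_k$ a bounded sequence.
There is a unique $f\in\cK\otimes\cH_\infty$ such that $(\phi\otimes1)f$ is the class of
the sequence $(\phi\otimes1)f_k$ for every $\phi\in\cK^*$, and $\|f\|\leq\lim\|f_k\|$.
This is seen by expanding in an orthonormal basis of $\cK$.
The construction commutes with the action of $\FF$ and with bounded operators
$J:\cK\to\cK'$. Thus $\|Jf\|\leq\lim\|Jf_k\|$.
Equality holds if $J$ has finite rank, and hence also if $J$ is compact.

We apply this to the $v_{k,i}$ and get $v_i\in\cK_i\otimes\cH_\infty$.
By \eqref{eq:good}, $v_i=h(\gamma_{ij})v_j$ on $B_i\cap B_j$, and $v_i$ takes values in
the space $\cH$ of $K$-invariant vectors.
Since $K$ is normal, $\cH$ is a representation of $\Gamma$. So $v$ is a global form.
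The inclusion of $\cK_i$ in $L^2$ is compact. Hence $\|v\|=1$, and the Ricci terms of
$Q(v_k)$ converge to those of $Q(v)$ (write $\Ric=(\Ric+b)-b$).
For the remaining terms we use the inequality with $J=\chi_i^{1/2}\nabla$.
We conclude that
\begin{equation}\label{eq:limit}
\text{$v$ is global},\qquad\|v\|=1,\qquad Q(v)\leq0 .
\end{equation}
Moreover $\ell_\nu(v)$ is the class of the sequence $\ell_\nu(v_k)$.
Indeed this holds for each $c_v(\gamma)$ by construction, and
$\max(\lambda,\kappa)^{-1}$ is a uniform limit of polynomials on $[0,4\#\Sigma]$.

\medskip
Step 3 (Conclusion):
Assume that the theorem is false.
For each $k$, let $n$ be the integer of Lemma \ref{lem:good} for $1/k$ and $K_k$.
Then there are $V$, $W$ and $Z$ which satisfy \eqref{eq:Z} with $\delta=1/n$ and
$\dim Z>dN+ne$. Thus $\dim Z'>dN$.
The conditions $\ell_1=\dots=\ell_d=0$ are $dN$ linear equations on $Z'$.
So they have a solution of norm 1, which gives a local form $(h_k,v_k)$.
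By Step 2, the limit satisfies \eqref{eq:limit} and $\ell_\nu(v)=0$ for all $\nu$.
This contradicts Lemma \ref{lem:periods}. \qed

\subsection{Quotients of the bidisc}

Let $\mathbb D$ be the unit disc.

\begin{prop}\label{prop:bidisc}
Let $\Gamma\subset PSU(1,1)^2$ be a torsion free cocompact lattice whose two projections
are dense, and let $M=\Gamma\backslash\mathbb D^2$ with the Poincar\'e metric.
Then for every $\theta>0$, Theorem \ref{thm:eigen} holds with $\theta$ in place of
$d(\Gamma)$, and with $\delta$ and $C$ depending also on $\theta$.
\end{prop}

\begin{proof}
Assume that the claim fails for some $\theta\leq1$.
As in Step 3, for each $k$ we get a space $Z'$ with $\dim Z'>\theta N$.
We choose $N':=\lceil\theta N\rceil$ orthonormal vectors in $Z'$.
We use their local forms as the first $N'$ columns of an $N\times N$ matrix whose other
columns are zero, and multiply it by $(N/N')^{1/2}$.
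This is a local form $v_k$ with values in the space $\cH_k$ of $N\times N$ matrices,
with the norm $N^{-1/2}\|\cdot\|_2$ and with $\FF$ acting by left multiplication.
It has norm 1 and satisfies \eqref{eq:good}.
By Step 2 we get a form $v$ with \eqref{eq:limit}.

Let $(\cM,\tau)$ be the tracial ultraproduct of the matrix algebras.
Then $L^2(\cM,\tau)$ is the closure in $\cH_\infty$ of the sequences which are bounded in
the operator norm.
For an $L^2$-form $\phi$ on $B_i$, the matrix $(v_{k,i},\phi)$ has operator norm at most
$\theta^{-1/2}\|\phi\|$, by the orthonormality of the chosen vectors.
Hence $v$ takes values in $L^2(\cM,\tau)$.

The forms $dz_1,dz_2,d\bar z_1,d\bar z_2$ span parallel line bundles preserved by $\Ric$.
So, as in Matsushima's vanishing theorem, $Q(v)$ is the sum of the values of $Q$ on the four
components of $v$. By \eqref{eq:bochner}, each component is closed and coclosed,
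and in particular smooth.
By symmetry we may assume that the component $f\,dz_1$ is not zero.
Since it is closed, $f=\sum_jf_jz_1^j$ is a holomorphic function of $z_1$ alone,
with $f_j\in L^2(\cM,\tau)$.
Since $\FF$ acts by unitaries of $\cM$, the $L^1(\cM,\tau)$-valued function
$(1-|z_1|^2)^2f^*f$ is $\Gamma$-invariant.
By the density of the first projection, it is a constant $P\neq0$.
Comparing the Taylor coefficients, we get $f_j^*f_l=0$ for $j\neq l$ and
$f_j^*f_j=(j+1)P$.
Thus the left supports of the $f_j$ are infinitely many orthogonal projections,
each equivalent to the support of $P$. This is impossible, because $\tau(1)=1$.
\end{proof}

\section{Moduli of twisted sheaves on a surface}\label{sect:moduli}

\subsection{The first cohomology group}

\begin{prop}\label{prop:h1}
Let $X$ be a compact connected K\"ahler manifold of complex dimension $p\geq2$.
There is a constant $C$ such that
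\[
h^1(X,V)+h^1(X,V^\vee)\leq d(\pi_1(X))\rk V+C\int_X\|\Theta\|_p^p
\]
for every Hermitian holomorphic vector bundle $V$ on $X$.
\end{prop}

\begin{proof}
We consider the operator on $V$-valued 1-forms which is $2\Delta_{\bar\partial}$ on
$(0,1)$-forms and $2\Delta_\partial$ on $(1,0)$-forms.
For a flat bundle it is the Hodge Laplacian, by the K\"ahler identities.
In general, the Weitzenb\"ock formula writes it as $\nabla^*\nabla+\Ric+W$, where $W$ is
a linear expression in $\Theta$ with universal coefficients.
So $\|W\|_p\leq C\|\Theta\|_p$.
Since $\overline V\cong V^\vee$ as bundles with connection, the kernel is
$H^1(X,V)\oplus\overline{H^1(X,V^\vee)}$.
We apply Theorem \ref{thm:eigen} to this kernel.
\end{proof}

\subsection{The dimension of the moduli spaces}

\begin{thm}\label{thm:main}
Let $(X,H)$ be a smooth polarized complex surface and $d:=d(\pi_1(X))$.
There is a constant $C=C(X,H)$ with the following property.
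Let $f:X'\to X$ be a connected finite \'etale cover of degree $n \geq 1$,
let $\alpha\in\Br(X')$, and let $E,F$ be $\alpha$-twisted sheaves which are
$\mu$-semi-stable of the same slope with respect to $f^*H$. Then
\begin{equation}\label{eq:main}
\ext^1(E,F)+\ext^1(F,E)\leq dn\rk E\cdot\rk F+C\Delta(E,F).
\end{equation}
If $X$ is as in Proposition \ref{prop:bidisc} and $H=K_X$, then $d$ may be replaced by any
$\theta>0$, with $C$ depending also on $\theta$.
\end{thm}

\begin{proof}
We fix a K\"ahler form $\omega\in c_1(H)$ and use $f^*\omega$ on $X'$.
First assume that $E$ and $F$ are $\mu$-stable and locally free.
We give $V:=\cH om(E,F)$ the metric of Lemma \ref{lem:energy}.
Then $f_*V$ is a Hermitian holomorphic bundle on $X$ of rank $n\rk E\cdot\rk F$, and
\[
\cE(f_*V)=\cE(V)=8\pi^2\Delta(E,F).
\]
We have $H^1(X,f_*V)=\Ext^1(E,F)$, and since $(f_*V)^\vee=f_*(V^\vee)$, also
$H^1(X,(f_*V)^\vee)=\Ext^1(F,E)$.
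So \eqref{eq:main} follows from Proposition \ref{prop:h1}, with a constant depending
only on $(X,\omega)$. We may assume that $C\geq2$.

The double dual of a $\mu$-stable sheaf is $\mu$-stable and locally free.
Hence, by Lemma \ref{lem:hull}, \eqref{eq:main} holds for all $\mu$-stable $E$ and $F$.
In general, $E$ and $F$ have filtrations whose factors are torsion free and $\mu$-stable
of the same slope.
The left side of \eqref{eq:main} is subadditive in each variable and the right side is
additive. Therefore \eqref{eq:main} holds.

For the last claim, we take the Poincar\'e metric as $\omega$ and use
Proposition \ref{prop:bidisc} in the proof of Proposition \ref{prop:h1}.
\end{proof}

Taking $X'=X$ and $E=F$, we get \eqref{eq:intro}.
Since $\Ext^1(E,E)$ is the Zariski tangent space of the moduli space at a stable
sheaf $E$, we also have the following.

\begin{cor}\label{cor:T}
Assume that $\pi_1(X)$ has property (T). Then there is a constant $C$ such that,
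on every finite \'etale cover of $X$, for every Brauer class and every positive rank,
the moduli space of stable twisted sheaves with discriminant $\Delta$ has
embedding dimension at most $C\Delta$ at each point.
\end{cor}

\begin{rem}
Let $X$ be a smooth surface cut out by very ample divisors on a smooth compact quotient of
an irreducible bounded symmetric domain of rank at least 2.
By the theorems of Lefschetz and Kazhdan, $\pi_1(X)$ is an infinite residually finite
group with property (T).
Corollary \ref{cor:T} then has content even for a fixed rank, because the term $cr^2$
of \eqref{eq:classical} grows with the degree of the cover.
\end{rem}

\begin{rem}
By the Riemann--Roch theorem, $\ext^1(E,E)>\Delta(E)-r^2\chi(\mathcal O_X)$.
So the linear growth in $\Delta$ cannot be improved.
For $E=F=\mathcal O_X^{\oplus r}$, the left side of \eqref{eq:main} is $b_1(X)r^2$.
So the coefficient $d$ is optimal if $d=b_1(X)$, for example if $\pi_1(X)$ is the product
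of a group with property (T), a free abelian group and fundamental groups of curves.
Proposition \ref{prop:bidisc} shows that it is not optimal in general, and we do not
know the best coefficient.
The hypothesis of Corollary \ref{cor:T} cannot be weakened to $b_1(X)=0$, since its
conclusion for $\mathcal O_{X'}$ says that every finite \'etale cover $X'$ is regular.
\end{rem}

\subsection{Yang--Mills connections}

We finish with the analogue of Theorem \ref{thm:main} without a complex structure.

\begin{cor}
Let $M$ be a closed connected Riemannian manifold of dimension $m\geq4$.
There is a constant $C$ such that, for every compact Lie group $G$ and every
Yang--Mills connection on a principal $G$-bundle over $M$,
\[
\mathrm{index}+\mathrm{nullity}\leq d(\pi_1(M))\dim G+C\int_M\|\ad\Theta\|_{m/2}^{m/2}.
\]
\end{cor}

\begin{proof}
Let $V$ be the complexified adjoint bundle.
The index and the nullity are those of the second variation on coclosed 1-forms.
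By \cite{BL}, it is $q(u)+(Wu,u)$ there, with
$(Wu)(\zeta)=2\sum_j[\Theta(e_j,\zeta),u(e_j)]$ for an orthonormal frame $\{e_j\}$.
We apply Theorem \ref{thm:eigen}.
\end{proof}

\begin{thebibliography}{[G-K-S]}

\bibitem[B-N]{BN}
Bader, U., Nowak, P. W.,
{\it Cohomology of deformations,}
arXiv:1401.5362

\bibitem[B-H-V]{BHV}
Bekka, B., de la Harpe, P., Valette, A.,
{\it Kazhdan's property (T),}
New Mathematical Monographs 11, Cambridge University Press, 2008

\bibitem[B-L]{BL}
Bourguignon, J.-P., Lawson, H. B.,
{\it Stability and isolation phenomena for Yang--Mills fields,}
Comm. Math. Phys. {\bf 79} (1981), 189--230

\bibitem[C]{C}
C\u ald\u araru, A.,
{\it Derived categories of twisted sheaves on Calabi--Yau manifolds,}
thesis, Cornell University, 2000

\bibitem[C-G-M]{CGM}
Connes, A., Gromov, M., Moscovici, H.,
{\it Conjecture de Novikov et fibr\'es presque plats,}
C. R. Acad. Sci. Paris S\'er. I {\bf 310} (1990), 273--277

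\bibitem[D-R-Y]{DRY}
Douglas, M. R., Reinbacher, R., Yau, S.-T.,
{\it Branes, bundles and attractors: Bogomolov and beyond,}
math.AG/0604597

\bibitem[F]{F}
Frank, R. L.,
{\it Cwikel's theorem and the CLR inequality,}
J. Spectr. Theory {\bf 4} (2014), 1--21

\bibitem[G-K-S]{GKS}
Gursky, M. J., Kelleher, C. L., Streets, J.,
{\it Index-energy estimates for Yang--Mills connections and Einstein metrics,}
arXiv:1901.04539

\bibitem[H-S-U]{HSU}
Hess, H., Schrader, R., Uhlenbrock, D. A.,
{\it Kato's inequality and the spectral distribution of Laplacians on compact
Riemannian manifolds,}
J. Differential Geom. {\bf 15} (1980), 27--37

\bibitem[Hu]{Hu}
Hundertmark, D.,
{\it On the number of bound states for Schr\"odinger operators with
operator-valued potentials,}
Ark. Mat. {\bf 40} (2002), 73--87

\bibitem[H-L]{HL}
Huybrechts, D., Lehn, M.,
{\it The geometry of moduli spaces of sheaves,}
2nd ed., Cambridge University Press, 2010

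\bibitem[K-S]{KS}
Korevaar, N. J., Schoen, R. M.,
{\it Global existence theorems for harmonic maps to non-locally compact spaces,}
Comm. Anal. Geom. {\bf 5} (1997), 333--387

\bibitem[Li]{Li}
Lieblich, M.,
{\it Moduli of twisted sheaves,}
Duke Math. J. {\bf 138} (2007), 23--118

\bibitem[M-Y]{MY}
Manuilov, V., You, C.,
{\it On almost representations of property (T) groups,}
arXiv:0708.1290

\bibitem[Mo]{Mo}
Mok, N.,
{\it Harmonic forms with values in locally constant Hilbert bundles,}
J. Fourier Anal. Appl., Special Issue (1995), 433--453

\bibitem[P]{P}
Perego, A.,
{\it Kobayashi--Hitchin correspondence for twisted vector bundles,}
Complex Manifolds {\bf 8} (2021), 1--95

\bibitem[R]{R}
Rumin, M.,
{\it Balanced distribution-energy inequalities and related entropy bounds,}
Duke Math. J. {\bf 160} (2011), 567--597

\bibitem[W]{W}
Wang, S.,
{\it Objective B-fields and a Hitchin--Kobayashi correspondence,}
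Trans. Amer. Math. Soc. {\bf 364} (2012), 2087--2107

\bibitem[Y]{Y}
Yoshioka, K.,
{\it Moduli spaces of twisted sheaves on a projective variety,}
Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. {\bf 45} (2006), 1--30

\end{thebibliography}
\end{document}
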